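\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{mathptmx}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\e{{\rm e}}
\def\d{{\rm d}}
\def\one{\mathbf{1}}
\def\M{\mathcal{M}}
\def\X{\mathcal{X}}
\def\U{\mathcal{U}}
\def\tr{\operatorname{tr}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{Double recurrence and return times near $L^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Bourgain's double recurrence and return times theorems hold for every pair of functions in $L(\log L)^5$, and that the bilinear Fej\'er means of such a pair converge almost everywhere. Both ergodic theorems are known to fail for pairs of integrable functions, while the range covered in the literature is $f\in L^p$, $g\in L^q$ with $1/p+1/q<3/2$. For the bilinear maximal function $\M$ we obtain the endpoint inequality
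$$
|\{\M(f,g)>\lambda\}|\lesssim \Big(\frac{\|f\|_1\|g\|_1}{\lambda}\Big)^{1/2}\log^2\Big(\e+\frac{\|f\|_\infty\|g\|_\infty}{\lambda}\Big),
$$
which is false without the logarithmic factor. The proofs of the maximal inequalities are self-contained.
\end{abstract}
\maketitle

\section{Introduction and main results}

Fix distinct nonzero integers $a,b$, and let $K_N$ be the Fej\'er kernel on $\T=\R/\Z$. The bilinear Fej\'er means of two functions on $\T$ are
$$
\mathsf F_N(f,g)(u)=\int_\T f(u+as)g(u+bs)K_N(s)\,\d s .
$$
They sum the product of the Fourier series of $f$ and $g$ with the weights $(1-|aj+bk|/N)_+$. By a \emph{system} we mean an invertible measure preserving transformation of a standard probability space. Given systems $(\Omega,T)$ and $(\Omega',S)$, the double recurrence and return times averages are
\begin{align*}
\mathsf D_N(f,g)(\omega)&=\frac1N\sum_{n=1}^N f(T^{an}\omega)g(T^{bn}\omega),\\
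\mathsf R_N(f,g)(\omega,\omega')&=\frac1N\sum_{n=1}^N f(T^{n}\omega)g(S^{n}\omega').
\end{align*}
We ask how close to $L^1$ both functions can be taken without losing almost everywhere convergence. Our first theorem shows that a power of the logarithm suffices. Write $\X=L(\log L)^5$ for the Orlicz space, over any probability space, of the functions with $\int|f|\log^5(\e+|f|)<\infty$.

\begin{theorem}\label{main}
{\rm(i)} The operators $\sup_N|\mathsf F_N|$ and $\sup_N|\mathsf D_N|$ map $\X\times\X$ into $L^{1/2,\infty}$. For all $f,g\in\X$, the means $\mathsf F_N(f,g)$ converge to $fg$ almost everywhere, and the averages $\mathsf D_N(f,g)$ converge almost everywhere.

{\rm(ii)} For $f\in\X(\Omega)$ put
$$
\rho(f)(\omega)=\sup_{(\Omega',S)}\ \sup_{\|g\|_{\X(\Omega')}\le1}\Big\|\sup_N|\mathsf R_N(f,g)(\omega,\cdot)|\Big\|_{L^1(\Omega')}.
$$
Then $\|\rho(f)\|_1\lesssim\|f\|_\X$. There is a set $\Omega_f$ of full measure such that, for every $\omega\in\Omega_f$, every system $(\Omega',S)$ and every $g\in\X(\Omega')$, the averages $\mathsf R_N(f,g)(\omega,\omega')$ converge for almost every $\omega'$.
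\end{theorem}

For a single Fourier series, the distance to $L^1$ has long been measured in logarithms. Antonov \cite{Ant} proved convergence in $L\log L\log\log\log L$, the preprint \cite{O1} reaches $L\log L$, and divergence occurs in the Orlicz classes of growth $o(t\sqrt{\log t})$ \cite{Gab}. Along lacunary subsequences, Di Plinio \cite{DP} proved convergence in $L\log\log L\log\log\log\log L$, a class which Lie \cite{Lie} showed to be essentially optimal for trigonometric series.

The bilinear convergence theorems belong to the same time-frequency theory, but there a whole range of Lebesgue exponents separates the published theorems from the counterexamples. For bounded $f$ and $g$, convergence of $\mathsf D_N$, and convergence of $\mathsf R_N$ in the sense of (ii), are theorems of Bourgain \cite{B1,B2}. Lacey \cite{Lac} proved that
$$
\M(f,g)(u)=\sup_{r>0}\frac1{2r}\int_{-r}^r|f(u+as)g(u+bs)|\,\d s
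$$
is bounded on $L^p\times L^q$ when $p,q>1$ and $1/p+1/q<3/2$, which extends double recurrence to these exponents. The return times theorem was brought to the same range by Demeter, Lacey, Tao and Thiele \cite{DLTT} and Demeter \cite{Dem}. For the bilinear Hilbert transform, the multi-frequency Calder\'on-Zygmund decomposition leads to endpoint estimates on the line $1/p+1/q=3/2$; see \cite{DT}, and \cite{Hu} for the recent results of Di Plinio and Hu. On the negative side, both ergodic theorems fail on $L^1\times L^1$ \cite{AB1,ABM}, and $\M$ is not of restricted weak type $(1,1,\frac12)$ \cite{AG}. A result in logarithmic classes was known for the last term of the double recurrence sum, divided by $N$ \cite{AB2}.

Theorem \ref{main} is derived from the following estimates. The first is a bilinear counterpart of the modified weak-type inequalities on which \cite{DP} is based.

\begin{theorem}\label{quant}
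{\rm(a)} For all bounded integrable $f,g$ on $\R$ and all $\lambda>0$,
\begin{equation}\label{weak}
|\{\M(f,g)>\lambda\}|\lesssim \Big(\frac{\|f\|_1\|g\|_1}{\lambda}\Big)^{1/2}\log^2\Big(\e+\frac{\|f\|_\infty\|g\|_\infty}{\lambda}\Big).
\end{equation}

{\rm(b)} Let $0<\alpha,\beta\le1$, and let $0\le f\le1$ have mean at most $\alpha$ on $[-1,2]$. Then
\begin{equation}\label{ret}
\int_0^1\sup_g\int_0^1\sup_{0<r\le1}\frac1{2r}\int_{-r}^r f(w+s)g(u+s)\,\d s\,\d u\,\d w\lesssim\alpha\beta\log^4\frac{\e}{\alpha\beta},
\end{equation}
where $g$ ranges over the $1$-periodic functions with values in $[0,1]$ and mean at most $\beta$.
\end{theorem}

We lift both operators to a form in three functions of two variables, as is done for the bilinear Hilbert transform in \cite{KTZ}. The proof then has two steps. First, at a negligible cost, the maximizing scale is rounded so that only polynomially many scales, in terms of $1/\alpha\beta$, occur near a typical point. Second, the lift of $f$ is split into pieces which do not concentrate on any rectangle of appreciable size. For such a piece, a bounded number of scales is controlled by the Hardy-Littlewood maximal theorem. Polynomial quantities enter the second step only through their logarithms.

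The first step rests on the monotonicity of an operator energy along the heat flow. Telescoping of this kind goes back to Kova\v c \cite{Kov} and, with Gaussians, to Durcik \cite{Dur}. The idea of coupling two adjacent functions in one matrix energy is, to our knowledge, due to the work \cite{O2} on the triangular Hilbert transform; we use no result from it. The notion of spreadness in the second step, and the greedy removal of dense rectangles, come from Kelley and Meka \cite{KM} and Kelley, Lovett and Meka \cite{KLM}.

Implied constants may depend on $a,b$. We write $M$ for the uncentered Hardy-Littlewood maximal operator, and $I_k(u)$ for the dyadic interval of length $2^{-k}$ containing $u$. A family $\mathcal J$ of dyadic intervals is \emph{$N$-Carleson} if $\sum_{I\in\mathcal J,\,I\subset I_0}|I|\le N|I_0|$ for every dyadic $I_0$. For operators, $\|\cdot\|_2$ is the Hilbert-Schmidt norm.

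Section \ref{s2} deduces Theorem \ref{main} from Theorem \ref{quant}. Section \ref{s3} contains the heat flow estimate, and Theorem \ref{quant} is proved in Section \ref{s4}. Section \ref{s5} collects remarks and the questions we leave open.

\section{Proof of Theorem \ref{main}}\label{s2}

For $f$ in the unit ball of $\X$, set $f_0=|f|\one_{\{|f|\le4\}}$ and $f_i=|f|\one_{\{2^{2^i}<|f|\le2^{2^{i+1}}\}}$ for $i\ge1$. Then
\begin{equation}\label{layers}
|f|=\sum_{i\ge0}f_i,\qquad \|f_i\|_\infty\le2^{2^{i+1}},\qquad\|f_i\|_1\lesssim2^{-5i}.
\end{equation}
We decompose $g$ in the same way.

\subsection*{Part (i)}
Extending sequences to functions that are constant on the intervals $[n-\frac12,n+\frac12)$ gives \eqref{weak} on $\Z$. Apply this to long orbit segments, integrate over $\Omega$, use the Cauchy-Schwarz inequality, and let the length of the segments tend to infinity. This is Calder\'on's transference, and it yields \eqref{weak} on $\Omega$ for $\sup_N|\mathsf D_N|$. The same inequality holds on $\T$ for $\sup_N|\mathsf F_N|$, because $K_N(s)\lesssim N(1+N|s|)^{-2}$ for $|s|\le\frac12$.

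Let $\M^*$ be either of these two operators. If $f,g$ are in the unit ball of $\X$, $\lambda\ge1$ and $C$ is a large constant, then
\begin{align*}
|\{\M^*(f,g)>C\lambda\}|&\le\sum_{i,j}|\{\M^*(f_i,g_j)>2^{-(i+j)/2}\lambda\}|\\
&\lesssim\lambda^{-1/2}\sum_{i,j}2^{(i+j)/4}\,2^{-5(i+j)/2}(2^i+2^j)^2\lesssim\lambda^{-1/2}.
\end{align*}
For $\lambda<1$ the bound is trivial. Bounded functions are dense in $\X$, and so are continuous functions on $\T$. Convergence holds for these dense classes, by \cite{B1} for $\mathsf D_N$ and by uniform continuity for $\mathsf F_N$. The maximal inequality extends it to $\X\times\X$.

\subsection*{Part (ii)}
Let $0\le f\le1$ with $\int f\le\alpha\le1$. Define $\rho_\beta(f)$ like $\rho(f)$, but with $g$ ranging over the functions with $0\le g\le1$ and $\int g\le\beta$. We claim that
\begin{equation}\label{rho}
\|\rho_\beta(f)\|_1\lesssim\alpha\beta\log^4(\e/\alpha\beta).
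\end{equation}
Restrict to $N\le N_0$. The truncated quantity is a Lipschitz function of the values $f(T\omega),\dots,f(T^{N_0}\omega)$, so it is measurable, and it increases with $N_0$. Let $\tilde\rho$ be the truncated quantity when the only second system allowed is the rotation of $\Z/P\Z$, with $P=2N_0$.

Given any $(\Omega',S)$ and $g$, periodize the segment $g(S^n\omega')$, $1\le n\le P$. Its mean $\beta(\omega')$ has integral at most $\beta$, and division by $\max(1,\beta(\omega')/\beta)$ makes it admissible for $\tilde\rho$. Its averages at the points $0\le y<N_0$ are those of $g$ at $S^y\omega'$. Hence the truncated $\rho_\beta(f)$ is at most $4\tilde\rho$.

Now apply \eqref{ret} to the step function equal to $f(T^n\omega)$ where $|Pw-n|<\frac12$, testing with step functions $g$ on the same grid. If $\alpha(\omega)$ is the mean of this step function on $[-1,2]$, we get
$$
\frac1P\sum_{0\le n<P}\tilde\rho(T^n\omega)\lesssim\max(\alpha,\alpha(\omega))\,\beta\log^4(\e/\alpha\beta).
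$$
Integrating in $\omega$ and letting $N_0\to\infty$ proves \eqref{rho}.

The bounds \eqref{layers} for $g_j$ are uniform over the unit ball of $\X$. So \eqref{rho}, applied to each pair of normalized layers, gives
$$
\|\rho(f)\|_1\lesssim\sum_{i,j}2^{-5(i+j)}(2^i+2^j)^4\lesssim1\qquad\text{when }\|f\|_\X\le1.
$$
Finally, let $f^{(n)}$ be bounded truncations of $f$ with $\sum_n\|f-f^{(n)}\|_\X<\infty$. Let $\Omega_f$ consist of the points at which $\rho(f)$ is finite, $\rho(f-f^{(n)})\to0$, and the return times theorem for bounded functions \cite{B2} holds for every $f^{(n)}$. For $\omega\in\Omega_f$, $g\in\X(\Omega')$ and any bounded $g'$, the oscillation at infinity of $\mathsf R_N(f,g)(\omega,\cdot)$ has $L^1(\Omega')$ norm at most a constant times
$$
\rho(f-f^{(n)})(\omega)\|g\|_\X+\rho(f)(\omega)\|g-g'\|_\X .
$$
This can be made arbitrarily small, which completes the proof. \qed

\section{Triangular forms and a heat flow estimate}\label{s3}

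Let $\Theta$ be a probability space. We write $\zeta=(z,\theta)\in\R\times\Theta$ and $\d\zeta=\d z\,\d\theta$. Let $F(x,y)$ and $G(y,\zeta)$ take values in $[0,1]$. All functions of the variables $x,y,\zeta$ in this section vanish unless their real arguments are $O(1)$. For a kernel $\psi$ on $\R$ put
$$
[\psi](x,\zeta)=\int F(x,y)G(y,\zeta)\psi(x+y+z)\,\d y .
$$
Let $\gamma_t$ be the centered Gaussian density of variance $t$, and set
$$
\varphi_k=\tfrac13\big(4\gamma_{4^{-k}}-\gamma_{4^{1-k}}\big).
$$
The next proposition says that the increments of $[\varphi_k]$ are nearly orthogonal to any family of functions which is thinly distributed and changes rarely.

\begin{proposition}\label{thin}
Let $0<m\le1$, and let $H_k(x,\zeta)$, $0\le k<k_*$, be real functions bounded by $1$ with the following properties.
\begin{itemize}
\item[(H1)] For every interval $I$ of length $2^{-k}$, we have $\int_I|H_k|\,\d x\lesssim m|I|$ for all $\zeta$, and $\int_{I\times\Theta}|H_k|\,\d\zeta\lesssim m|I|$ for all $x$.
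\item[(H2)] For each $\zeta$ and $k\ge1$, the function $(H_k-H_{k-1})(\cdot,\zeta)$ is supported in a union of $n_k(\zeta)$ intervals of length $2^{-k}$, where $\sum_k2^{-k}n_k(\zeta)\lesssim1/m$.
\end{itemize}
Then, uniformly in $k_*$,
$$
\sum_k\Big|\iint H_k\,[\varphi_{k+1}-\varphi_k]\,\d x\,\d\zeta\Big|\lesssim m^{1/5}.
$$
\end{proposition}

\subsection{A trace inequality and a monotone energy}
Rename the variables $x,y,\zeta$ as $x_1,x_2,x_3$. Gaussian weights in $x_3$ will depend on its real coordinate only. Let $B_{12}=F$, $B_{23}=G$, let $B_{31}$ be a third bounded real kernel, and let $B_{ji}$ be the transpose of $B_{ij}$. Below, $\{i,j,l\}=\{1,2,3\}$.

For $t>0$ and $p\in\R^3$, let $\mathcal H_i$ be the $L^2$ space of the probability measure with density $\gamma_{2t}(x_i-p_i)$, and regard $B_{ij}$ as an operator from $\mathcal H_j$ to $\mathcal H_i$. Let $d_i$ be multiplication on $\mathcal H_i$ by
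$$
\sqrt t\,\partial_{p_i}\gamma_t(x_i-p_i)/\gamma_{2t}(x_i-p_i),
$$
a function bounded by an absolute constant. Set
\begin{align*}
\Lambda(t,p)&=\tr(d_1B_{12}d_2B_{23}d_3B_{31})\\
&=t^{3/2}\partial_{p_1}\partial_{p_2}\partial_{p_3}\iiint B_{12}B_{23}B_{31}\prod_i\gamma_t(x_i-p_i)\,\d x_i .
\end{align*}
Let $R_i=(B_{ij},B_{il}):\mathcal H_j\oplus\mathcal H_l\to\mathcal H_i$, and for $\sigma>0$ define
$$
P_i=R_iR_i^*(\sigma^2+R_iR_i^*)^{-1},\qquad \Gamma_i^\sigma=\tr(P_id_iP_id_i).
$$

\begin{lemma}\label{trace}
We have $|\Lambda|\lesssim\sum_\sigma\sigma^3(\Gamma_1^\sigma+\Gamma_2^\sigma+\Gamma_3^\sigma)$, where $\sigma$ runs over the powers of $2$ not exceeding $2\max\|B_{ij}\|$.
\end{lemma}

\begin{proof}
Let $B^{\le\sigma}$ be the part of $B$ with singular values at most $\sigma$, and put $B^\sigma=B^{\le\sigma}-B^{\le\sigma/2}$. Telescoping in $\sigma$ writes $\Lambda$ as a sum, over the stated $\sigma$ and the three cyclic orders $(i,j,l)$, of terms
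$$
\tr(d_iB_{ij}^\sigma d_jB'_{jl}d_lB'_{li}),
$$
where each $B'$ is $B^{\le\sigma}$ or $B^{\le\sigma/2}$. Let $\Pi_i,\Pi_j$ be the projections onto the left and right singular spaces of $B_{ij}^\sigma$. The term is at most
$$
\sigma\,\|\Pi_jd_jB'_{jl}\|_2\,\|d_l\|\,\|B'_{li}d_i\Pi_i\|_2 .
$$
The function $v\mapsto v/(\sigma^2+v)$ is operator monotone, and both $B_{ji}B_{ji}^*$ and $B_{jl}B_{jl}^*$ are at most $R_jR_j^*$. Therefore $\Pi_j\le5P_j$ and $B'_{jl}(B'_{jl})^*\le2\sigma^2P_j$. It follows that $\|\Pi_jd_jB'_{jl}\|_2^2\le10\sigma^2\Gamma_j^\sigma$. The last factor is estimated in the same way by $\Gamma_i^\sigma$.
\end{proof}

Fix $\sigma$ and let $\Phi(v)=v/\sigma^2-\log(1+v/\sigma^2)$. Define $W_i$ like $R_i$, except that the weight in $x_i$ has variance $t$ instead of $2t$. Put
$$
E_i=\tr\Phi(W_iW_i^*)=\tr\Phi(W_i^*W_i),
$$
and let $E_{ij}$ be the same quantity with $B_{il}$ replaced by zero. With $c=512$, set
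$$
E=\sum_i(E_i+cE_{ij}+cE_{il}),\qquad \varpi(t,p)=\gamma_{ct}(p_1+p_2+p_3).
$$

\begin{lemma}\label{flow}
We have
$$
\sum_i\int\Gamma_i^\sigma\,\varpi\,\d p\le-4t\,\frac{\d}{\d t}\int E\,\varpi\,\d p .
$$
\end{lemma}

\begin{proof}
Fix $i$. Conjugating by the square roots of the weights, we let all operators act on unweighted spaces. Then $U=W_i^*W_i$ is linear in the weight of $x_i$. Also $V=W_iW_i^*=V_j+V_l$, where $V_j$ is linear in the weight of $x_j$ and does not involve that of $x_l$, and symmetrically for $V_l$. These are smooth trace class valued functions of $p$ and of the three variances. Their Gaussian decay justifies the integrations by parts below.

The second derivative of $\tr\Phi$ at a positive operator $V$ is
$$
\langle Z,Z'\rangle_V=\tr\big((\sigma^2+V)^{-1}Z(\sigma^2+V)^{-1}Z'\big).
$$
This form is nonnegative on self-adjoint operators, and $\langle Z,Z\rangle_V$ decreases as $V$ increases. Write $\partial_i=\partial_{p_i}$ and
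$$
q_i=\langle\partial_iU,\partial_iU\rangle_U,\qquad q_j=\langle\partial_jV,\partial_jV\rangle_V,\qquad q_l=\langle\partial_lV,\partial_lV\rangle_V .
$$
Each weight solves a heat equation. Differentiating in each variance, in the representation which is linear in the corresponding weight, we get
$$
\partial_tE_i=\tfrac12(\partial_i^2E_i-q_i)+(\partial_j^2E_i-q_j)+(\partial_l^2E_i-q_l).
$$
Since $\varpi$ depends on $p$ only through $p_1+p_2+p_3$, all second derivatives of $E_i$ in $p$ have the same integral against $\varpi$. Using also $\partial_t\varpi=\frac c2\partial_j\partial_l\varpi$, we find
\begin{equation}\label{deriv}
\frac{\d}{\d t}\int E_i\varpi=\int\Big(\frac{5+c}2\,\partial_j\partial_lE_i-\frac{q_i}2-q_j-q_l\Big)\varpi .
\end{equation}
As $\partial_j\partial_lV=0$, we have $\partial_j\partial_lE_i=\langle\partial_jV,\partial_lV\rangle_V\le\frac12(q_j+q_l)$. Thus
$$
\frac{\d}{\d t}\int E_i\varpi\le\int\Big(c(q_j+q_l)-\frac{q_i}2\Big)\varpi .
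$$
For $E_{ij}$ the mixed derivative in \eqref{deriv} vanishes. Because $V_j\le V$ and $\partial_jV_j=\partial_jV$, this gives
$$
\frac{\d}{\d t}\int E_{ij}\varpi\le-\int\langle\partial_jV_j,\partial_jV_j\rangle_{V_j}\,\varpi\le-\int q_j\varpi .
$$
Hence the derivative of $\int(E_i+cE_{ij}+cE_{il})\varpi$ is at most $-\frac12\int q_i\varpi$.

It remains to compare $q_i$ with $\Gamma_i^\sigma$. On $\mathcal H_j\oplus\mathcal H_l$ we have $\sqrt t\,\partial_iU=R_i^*d_iR_i$, and $U\le\sqrt2R_i^*R_i$ because $\gamma_t\le\sqrt2\gamma_{2t}$. Since $R_i(\sigma^2+R_i^*R_i)^{-1}R_i^*=P_i$, it follows that $tq_i\ge\frac12\Gamma_i^\sigma$.
\end{proof}

\subsection{Proof of Proposition \ref{thin}}
Let $\kappa=m^{1/4}$. For $t\in[4^{-k-3},4^{-k-2}]$ we take $B_{31}=H_k/\kappa$.

With $t_k=4^{-k}$ we have $3(\varphi_{k+1}-\varphi_k)=4\gamma_{t_k/4}-5\gamma_{t_k}+\gamma_{4t_k}$. This combination annihilates affine functions of the variance. By Taylor's formula and the heat equation,
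$$
\varphi_{k+1}-\varphi_k=\int_{t_k/4}^{4t_k}\chi(v)\,\gamma_v''''\,\d v,\qquad|\chi|\lesssim t_k .
$$
For $t$ in the range above, this equals $\gamma_{3t}*\psi'''$, where $\psi=\int\chi(v)\gamma'_{v-3t}\,\d v$ satisfies $|\psi|\lesssim t^{3/2}\gamma_{ct}$. Three integrations by parts give
$$
\iint H_k[\varphi_{k+1}-\varphi_k]=-\kappa t^{-3/2}\int\Lambda(t,p)\,\psi(p_1+p_2+p_3)\,\d p .
$$
Averaging over $t$, we bound the sum in the proposition by a constant times
\begin{equation}\label{start}
\kappa\int_{4^{-k_*-2}}^{4^{-2}}\int|\Lambda|\,\varpi\,\d p\,\frac{\d t}t .
\end{equation}
By (H1), every row and every column of $B_{31}$ has Gaussian $L^2$ norm $\lesssim\sqrt m/\kappa\le1$. In particular $\|B_{31}\|\lesssim1$, and only $\sigma\lesssim1$ occur in Lemma \ref{trace}.

Fix $\sigma$, integrate Lemma \ref{flow} over each range of $t$, and add. Since $0\le\Phi(v)\le v/\sigma^2$, we always have $0\le\int E\varpi\lesssim\sigma^{-2}$. Hence
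\begin{equation}\label{jumps}
\sum_i\iint\Gamma_i^\sigma\,\varpi\,\d p\,\frac{\d t}t\lesssim\sigma^{-2}+\sum_{k\ge1}\int|E(H_k)-E(H_{k-1})|\,\varpi\,\d p,
\end{equation}
where the $k$-th term is evaluated at $t=4^{-k-2}$.

Put $\Delta_k=H_k-H_{k-1}$, and move along the segment from $H_{k-1}$ to $H_k$. Each summand of $E$ which involves $H$ is a constant multiple of $\tr\Phi(WW^*)$, where one block of $W$ is $B=H/\kappa$ and the target variable of $W$ is $x$ or $\zeta$. Its derivative along the segment is
\begin{equation}\label{grad}
2\sigma^{-2}\kappa^{-1}\iint D(x,\zeta)\,\Delta_k(x,\zeta),
\end{equation}
integrated against the Gaussian weights. Here $D$ is the kernel of $PB$, and $P=WW^*(\sigma^2+WW^*)^{-1}$. We estimate $D$ in two ways, using that the rows of $W$ have $L^2$ norm $O(1)$.

First, $\|W^*(\sigma^2+WW^*)^{-1}\|\le\sigma^{-1}$, so the rows of $P$ have norm $\lesssim\sigma^{-1}$. The columns of $B$ have norm $\lesssim\sqrt m/\kappa$. Thus $|D|\lesssim\sigma^{-1}\sqrt m/\kappa$. By (H1) and (H2), $\sum_k\|\Delta_k\|_1\lesssim1$. So the sum over $k$ in \eqref{jumps} is $\lesssim\sigma^{-3}\sqrt m/\kappa^2=\sigma^{-3}$.

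Second, $D(\cdot,\zeta)$ has Gaussian $L^2$ norm $O(1)$ for each $\zeta$. Indeed, if the target variable is $x$, this function is the contraction $P$ applied to a column of $B$. If the target variable is $\zeta$, it is part of a row of $PW=W\cdot W^*W(\sigma^2+W^*W)^{-1}$. Moreover, by (H2) and the triangle inequality, the Gaussian $L^2$ norm of $\Delta_k(\cdot,\zeta)$ has integral $\lesssim2^{-k}n_k(\zeta)$ with respect to $p_1$. By \eqref{grad}, the sum over $k$ in \eqref{jumps} is therefore also $\lesssim\sigma^{-2}\kappa^{-1}m^{-1}\le\sigma^{-2}m^{-2}$.

With Lemma \ref{trace}, we conclude that \eqref{start} is
$$
\lesssim\kappa\sum_{\sigma\lesssim1}\big(\sigma+\min(1,\sigma m^{-2})\big)\lesssim m^{1/4}\log(2/m)\lesssim m^{1/5}.
$$
The proposition is proved. \qed

\section{Proof of Theorem \ref{quant}}\label{s4}

Let $0<\alpha,\beta\le1$ and $L=\log(\e/\alpha\beta)$. Let $A_r(f,g)$ be the average of radius $r$ in the definition of $\M$. Part (a) will follow from a local statement, which we prove together with part (b).

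\begin{proposition}\label{local}
Let $0\le f,g\le1$. Call a dyadic interval \emph{tame} if the means of $f$ and $g$ over every interval containing it are at most $\alpha$ and $\beta$ respectively. Then, for every dyadic $I_0$,
$$
\int_{I_0}\sup\big\{A_{|I|}(f,g)(u):u\in I\subset I_0,\ I\text{ tame}\big\}\,\d u\lesssim\alpha\beta L^4|I_0| .
$$
\end{proposition}

\subsection{The two liftings}
In both estimates it suffices to treat the radii $2^{-k}$, $0\le k\le k_*$, uniformly in $k_*$.

\emph{Case I: Proposition \ref{local}.} We may assume that $I_0=[0,1)$ and that it is tame. Cut $f$ and $g$ off outside a bounded interval, so that $\|f\|_1\lesssim\alpha$ and $\|g\|_1\lesssim\beta$. Let $\Theta$ be a point, put $u=-bx-az$, and let $\U=\{(x,z):x,u\in[0,1)\}$. With $C$ so large that $|z|\le C$ on $\U$, set
$$
F(x,y)=f((a-b)x+ay)\one_{[0,1)}(x),\quad G(y,z)=g(by+(b-a)z)\one_{[-C,C]}(z).
$$
On $\U$ we have $[\psi]=\int f(u+as)g(u+bs)\psi(s)\,\d s$. We call $k\le k_*$ \emph{allowed} at a point of $\U$ if $I_k(u)$ is tame.

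\emph{Case II: part {\rm(b)}.} Cut $f$ off outside $[-1,2]$. With finitely many radii, the inner integral in \eqref{ret} is continuous in $g\in L^1(\T)$. So it is enough to treat a measurable choice of $g$ taking finitely many values. Let $g_z$ be the function chosen at $w=-z$. Let $\Theta=\T$, put $u=\theta-x$ modulo $1$, let $\U=[0,1)\times(-1,0]\times\Theta$, and set
$$
F(x,y)=f(x+y)\one_{[0,1)}(x),\quad G(y,\zeta)=g_z(\theta+y+z)\one_{[-2,2]}(y)\one_{(-1,0]}(z).
$$
On $\U$ we have $[\psi]=\int f(w+s)g_z(u+s)\psi(s)\,\d s$. Every $k\le k_*$ is allowed.

Write $A_k=[2^k\one_{\{|s|\le2^{-k}\}}]$. In both cases our task is to prove
\begin{equation}\label{goal}
\int_\U\max_{k\text{ allowed}}A_k\lesssim\alpha\beta L^4 .
\end{equation}
If $k$ is allowed, then so is every smaller nonnegative integer. We also have
\begin{equation}\label{mass}
\iint F\lesssim\alpha,\qquad \sup_y\int G(y,\zeta)\,\d\zeta\lesssim\beta,\qquad\text{and hence}\quad\int_\U[1]\lesssim\alpha\beta .
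\end{equation}

Call a dyadic cube $Q=I_Q\times J_Q\times K_Q$ of side $\ell_Q\le1$ \emph{diagonal} if it contains a point with $|x+y+z|\le\ell_Q$. The ancestors of side at most $1$ of a diagonal cube are diagonal, and two sides of a diagonal cube determine the third up to $O(1)$ choices. Suppose that $k$ is allowed at $(x,\zeta)$, that $R$ is diagonal with $\ell_R\ge2^{-k}$, and that $(x,z)\in I_R\times K_R$. Then
\begin{equation}\label{deg}
\int_{K_R\times\Theta}G(y,\zeta')\,\d\zeta'\lesssim\beta\ell_R\qquad\text{for all }y\in J_R .
\end{equation}
In Case I this follows from tameness, since the argument of $g$ stays within $O(\ell_R)$ of $u$. In Case II it follows by integrating in $\theta$.

The next lemma is \eqref{goal} when few scales are in use. Its proof is given in Subsection \ref{ss43}.

\begin{lemma}\label{few}
Let $k(x,\zeta)$ be a measurable choice of allowed scales on a set $\U'\subset\U$, and let $N\ge1$. Suppose that, for each $\zeta$, the family of intervals $I_{k(x,\zeta)}(x)$ with $(x,\zeta)\in\U'$ is $N$-Carleson. Then
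$$
\int_{\U'}A_{k(x,\zeta)}\lesssim\alpha\beta\log^4(\e N/\alpha\beta).
$$
\end{lemma}

\subsection{Rounding the scales}
We deduce \eqref{goal} from Lemma \ref{few}. The identity
$$
\gamma_{4^{-k}}=\frac34\sum_{i=0}^k4^{i-k}\varphi_i+4^{-k-1}\gamma_4
$$
gives $A_k\lesssim\max_{i\le k}|[\varphi_i]|+[1]$. By \eqref{mass}, it suffices to bound $\int_\U h\,[\varphi_{k(u)}]$, where $k(u)$ is a maximizing allowed scale and $h(u)$ is a sign. These are functions of $u\in[0,1)$ in Case I. In Case II they also depend on $z$, which we freeze during the following construction.

Let $\mathcal E_i=\{u:k(u)=i\}$, and define
$$
V_k(u)=\sum_{i=0}^k2^i|\mathcal E_i\cap I_i(u)|,\qquad V_*(u)=V_{k(u)}(u).
$$
The function $V_k$ is constant on dyadic intervals of length $2^{-k}$ and increases with $k$. Its increments from scale $k$ onward have total integral at most $|I|$ over each such interval $I$, and $\int V_{k_*}=1$. For almost every $u$, we have $V_k(u)<V_*(u)$ exactly when $k<k(u)$.

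Write $\langle v\rangle_n=\lfloor2^nv\rfloor$, and take $n_0=\lceil5\log_2(1/\alpha\beta)\rceil$. Let $k'(u)\le k(u)$ be the least $k\ge0$ with $\langle V_k\rangle_{n_0}=\langle V_*\rangle_{n_0}$. The interval $I_{k'(u)}(u)$ is either $[0,1)$ or an interval at which $\langle V_k\rangle_{n_0}$ increases. These intervals form a $(2^{n_0}+2)$-Carleson family $\mathcal J$.

We have $k'(u)\le k<k(u)$ exactly when, for a necessarily unique $n>n_0$,
\begin{equation}\label{digit}
\langle V_k\rangle_{n-1}=\langle V_*\rangle_{n-1}\quad\text{and}\quad\langle V_k\rangle_n<\langle V_*\rangle_n .
\end{equation}
Let $h_k^n$ be $h$ times the indicator of \eqref{digit}. Then
\begin{equation}\label{chain}
h\,[\varphi_{k(u)}]-h\,[\varphi_{k'(u)}]=\sum_{n>n_0}\sum_kh_k^n\,[\varphi_{k+1}-\varphi_k].
\end{equation}
Put $m=2^{1-n}$. On the support of $h_k^n$ we have $0<V_*-V_k<m$. So, for dyadic $I$ of length $2^{-k}$,
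$$
\int_I|h_k^n|\le\int_I\ \sum_{i>k:\,V_i-V_k<m}(V_i-V_{i-1})\le m|I| .
$$
Condition \eqref{digit} depends on $k$ only through $\langle V_k\rangle_n$. Hence $h_k^n-h_{k-1}^n$ is supported on the intervals of length $2^{-k}$ at which $\langle V_k\rangle_n$ increases. Summed over $k$, these have total length at most $2^n=2/m$.

It follows that $H_k=h_k^n(u)\one_\U$ satisfies (H1) and (H2). Indeed, $u$ is affine in $x$ with nonzero slope in both cases (modulo $1$ in Case II). The second half of (H1) holds in Case I because $u$ is affine in $z$ with nonzero slope, and in Case II by integration in $\theta$. By Proposition \ref{thin}, the integral of \eqref{chain} over $\U$ is $O(2^{-n_0/5})=O(\alpha\beta)$.

To treat the remaining term, observe that
$$
|[\varphi_{k'}]|\lesssim[1]+\sum_{0\le i\le k'}2^{-i}A_{k'-i}.
$$
The $i$-th ancestors of the members of $\mathcal J$ form a $2^i(2^{n_0}+2)$-Carleson family. For fixed $\zeta$, a dyadic interval in $u$ corresponds to $O(1)$ dyadic intervals in $x$ of the same length, and conversely. So Lemma \ref{few} applies to the scale $k'-i$ on the set $\{k'\ge i\}$, with $N\lesssim2^i(\alpha\beta)^{-5}$. We obtain
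$$
\int_\U|[\varphi_{k'}]|\lesssim\alpha\beta+\alpha\beta\sum_{i\ge0}2^{-i}(L+i)^4\lesssim\alpha\beta L^4,
$$
which proves \eqref{goal}.

\subsection{Proof of Lemma \ref{few}}\label{ss43}
All dyadic squares considered here have side between $2^{-k_*}$ and $1$. Put $\tau=\alpha\beta/(\e N)$ and $L'=\log(1/\tau)$. We begin by decomposing $F$.

\begin{lemma}\label{spread}
There is a finite family of \emph{pieces} $\nu$, each consisting of a dyadic square $S_\nu$, a measurable rectangle $X_\nu\times Y_\nu\subset S_\nu$ and a number $\delta_\nu\ge\alpha$, with the following properties. Write $\mu_\nu=|X_\nu||Y_\nu|/|S_\nu|$.
\begin{itemize}
\item[(1)] We have $\log(\e/\mu_\nu)\lesssim L'^2$ and $\sum_\nu\delta_\nu|X_\nu||Y_\nu|\lesssim\alpha L'$.
\item[(2)] On each dyadic square $S$ we have $F=\sum_{\nu:\,S_\nu\supset S}F_{\nu,S}$, where $F_{\nu,S}\ge0$ is supported in $S\cap(X_\nu\times Y_\nu)$ and
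\begin{equation}\label{sp}
\iint_{X\times Y}F_{\nu,S}\le\delta_\nu|X||Y|+\tau\mu_\nu|S|
\end{equation}
for all measurable rectangles $X\times Y\subset S$.
\end{itemize}
\end{lemma}

\begin{proof}
The pieces of generation zero are the $O(1)$ unit squares $S_\nu$ meeting the support of $F$. For these, $X_\nu\times Y_\nu=S_\nu$, $\delta_\nu=\alpha$, and the initial function is $F\one_{S_\nu}$.

Given a piece $\nu$ with its initial function, visit the dyadic squares $S\subset S_\nu$ in order of decreasing size. As long as the current function violates \eqref{sp} on some $X\times Y\subset S$, which we may take inside $X_\nu\times Y_\nu$, remove its restriction to $X\times Y$. This restriction becomes the initial function of a piece $\nu'$ of the next generation. The new piece has square $S$ and rectangle $X\times Y$, and $\delta_{\nu'}$ is twice the mean of the removed function on $X\times Y$. Each removal takes away mass greater than $\tau\mu_\nu|S|$, so there are finitely many. Let $F_{\nu,S}$ be what is left on $S$ when the visit to $S$ ends.

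We have $\delta_{\nu'}>2\delta_\nu$ and, since $F\le1$, also $\mu_{\nu'}>\tau\mu_\nu$. A piece with $\delta_\nu\ge1$ has no offspring. So there are $O(L')$ generations, which gives the bound on $\mu_\nu$. Property (2) holds by construction. Within one generation the initial functions add up to at most $F$, and each generation after the zeroth contributes at most $2\iint F\lesssim\alpha$ to the sum in (1).
\end{proof}

Fix a piece and drop the index $\nu$ from $X,Y,\delta,\mu$. Let $\xi(I)=|X\cap I|/|I|$ and $\eta(J)=|Y\cap J|/|J|$. Define \emph{stopping squares} as follows. The first is $S_\nu$. The children of a stopping square $I\times J$ are the maximal dyadic squares $I'\times J'\subset I\times J$ which meet $X\times Y$ in positive measure and satisfy $\xi(I')>2\xi(I)$ or $\eta(J')>2\eta(J)$. We claim that
\begin{equation}\label{corona}
\sum_{S\text{ stopping}}|S\cap(X\times Y)|\lesssim|X||Y|\log(\e/\mu).
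\end{equation}
Choose a point uniformly in $X\times Y$, and let $\xi_k,\eta_k$ be the two densities on the dyadic square of side $2^{-k}$ containing it. Both $1/\xi_k$ and $1/\eta_k$ are supermartingales. Let $r$ be the factor by which either density changes between one stopping square and the next, or the finest scale if there is no next. By optional stopping, $\mathbb E(1/r)\le1$. Since
$$
\log r\ge1-1/r+\tfrac16\one_{\{r>2\}},
$$
we get $\mathbb E\log r\ge\frac16\mathbb P(r>2)$. The total increase of $\log(\xi_k\eta_k)$ is at most $\log(1/\mu)$. Hence the expected number of stopping squares containing the point is at most $1+6\log(1/\mu)$, which is \eqref{corona}.

We now estimate the integral in Lemma \ref{few}. For a diagonal cube $Q$ and a point $\zeta$ with $z\in K_Q$, let
$$
E_Q^\zeta=\{x\in I_Q:(x,\zeta)\in\U',\ 2^{-k(x,\zeta)}=\ell_Q\}.
$$
For fixed $\zeta$ these sets have bounded overlap, and
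$$
\int_{\U'}A_{k(x,\zeta)}\le\sum_Q\int_{K_Q\times\Theta}\frac1{\ell_Q}\int_{E_Q^\zeta}\int_{J_Q}F(x,y)G(y,\zeta)\,\d y\,\d x\,\d\zeta .
$$
Insert the decomposition of $F$ on $I_Q\times J_Q$, and consider the contribution of our fixed piece. The function $G(\cdot,\zeta)$ is an average of indicator functions. So \eqref{sp} bounds the integrand in $\zeta$ by
\begin{equation}\label{two}
\delta\,|E_Q^\zeta\cap X|\,G_Q(\zeta)+\tau\mu\ell_Q,\qquad G_Q(\zeta)=\frac1{\ell_Q}\int_{Y\cap J_Q}G(y,\zeta)\,\d y .
\end{equation}
We use this only when $E_Q^\zeta$ is not empty.

Let $\ell_\nu$ be the side of $S_\nu$. For fixed $\zeta$, the Carleson hypothesis gives $\sum_Q\ell_Q\lesssim N\ell_\nu$, the sum being over the cubes with $I_Q\times J_Q\subset S_\nu$ and $E_Q^\zeta\ne\emptyset$. The relevant values of $z$ lie in an interval of length $O(\ell_\nu)$. The second term of \eqref{two} therefore contributes
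\begin{equation}\label{err}
\lesssim\tau N\mu\ell_\nu^2=\tau N|X||Y|\le\beta\delta|X||Y| .
\end{equation}

The first term of \eqref{two} vanishes unless $I_Q\times J_Q$ meets $X\times Y$ in positive measure. Group the remaining cubes according to the smallest stopping square $S=I\times J$ containing $I_Q\times J_Q$, and then according to their ancestor $R=I\times J\times K$. There are $O(1)$ choices of $R$ for each $S$, and \eqref{deg} holds for every $R$ that occurs. Fix one group, and write $\xi=\xi(I)$, $\eta=\eta(J)$, $\ell=\ell_R$. For every cube between a member of the group and $R$, the densities of $X$ and $Y$ on its sides are at most $2\xi$ and $2\eta$. In particular $G_Q(\zeta)\le2\eta$.

Fix $\zeta\in K\times\Theta$ and $\lambda>0$. If $G_Q(\zeta)>\lambda$, then $J_Q$ lies in a maximal dyadic interval $J'\subset J$ on which $\one_YG(\cdot,\zeta)$ has mean greater than $\lambda$. Given $J'$ and $z$, the ancestor of $Q$ with second side $J'$ has $O(1)$ possible first sides. Each of these contains a portion of $X$ of measure at most $2\xi|J'|$. By bounded overlap,
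$$
\sum_{Q:\,G_Q(\zeta)>\lambda}|E_Q^\zeta\cap X|\lesssim\xi\sum_{J'}|J'|\le\xi\min\Big(\ell,\ \frac1\lambda\int_{Y\cap J}G(y,\zeta)\,\d y\Big).
$$
Integrate over $0<\lambda<2\eta$, splitting the range at $\lambda=\beta\eta$. This gives
$$
\sum_Q|E_Q^\zeta\cap X|\,G_Q(\zeta)\lesssim\xi\Big(\beta\eta\ell+\log(2/\beta)\int_{Y\cap J}G(y,\zeta)\,\d y\Big).
$$
By \eqref{deg}, the integral of the right side over $K\times\Theta$ is
$$
\lesssim\beta L'\xi\eta\ell^2=\beta L'\,|S\cap(X\times Y)| .
$$
We sum over the stopping squares by \eqref{corona}, and add \eqref{err}. The piece $\nu$ thus contributes $\lesssim\beta L'^3\delta_\nu|X_\nu||Y_\nu|$. By Lemma \ref{spread}(1), the total is $\lesssim\alpha\beta L'^4$.

This proves Lemma \ref{few}, and with it Proposition \ref{local} and part (b) of Theorem \ref{quant}. \qed

\subsection{Proof of part (a)}
We may assume that $0\le f,g\le1$, that neither function is zero, and that $\|f\|_\infty=\|g\|_\infty=1$. For a dyadic interval $I$, let $\alpha(I)$ and $\beta(I)$ be the suprema of the means of $f$ and $g$ over the intervals containing $I$. For powers of two $\alpha,\beta\le1$, let $\mathcal I_{\alpha,\beta}$ consist of the $I$ with
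$$
\alpha/2<\alpha(I)\le\alpha,\qquad\beta/2<\beta(I)\le\beta .
$$
The maximal elements of $\mathcal I_{\alpha,\beta}$ lie in $\{Mf>\alpha/2\}\cap\{Mg>\beta/2\}$. So their total length is $\lesssim(\|f\|_1\|g\|_1/\alpha\beta)^{1/2}$. Applying Proposition \ref{local} to each of them gives
$$
\int\sup_{u\in I\in\mathcal I_{\alpha,\beta}}A_{|I|}(f,g)(u)\,\d u\lesssim(\alpha\beta\|f\|_1\|g\|_1)^{1/2}\log^4(\e/\alpha\beta).
$$
For $v>0$, the set $\mathcal B=\{Mf>\|f\|_1/v\}\cup\{Mg>\|g\|_1/v\}$ has measure $O(v)$. Outside $\mathcal B$, only $\alpha<2\|f\|_1/v$ and $\beta<2\|g\|_1/v$ occur. Summing over these values, we obtain
\begin{equation}\label{major}
\int_{\R\setminus\mathcal B}\M(f,g)\lesssim\frac{\|f\|_1\|g\|_1}v\log^4\Big(\e+\frac{v^2}{\|f\|_1\|g\|_1}\Big).
\end{equation}
Take $v^2=\lambda^{-1}\|f\|_1\|g\|_1\log^4(\e+1/\lambda)$. The right side of \eqref{major} is then $O(\lambda v)$, and Chebyshev's inequality gives $|\{\M(f,g)>\lambda\}|\lesssim v$. This is \eqref{weak}. \qed

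\section{Remarks and complements}\label{s5}

\subsection{A comparison with the multi-frequency decomposition}
In \cite{DP}, the large part of $f$ is replaced by its projection onto the frequencies in use. For lacunary frequencies, Zygmund's inequality bounds the $L^2$ norm of this projection with only a logarithmic loss. For arbitrary frequencies the loss is a power of their number, and the resulting bilinear estimates \cite{DT} sit on the line $1/p+1/q=3/2$. In our argument, the $L^2$ theory serves only to bound the number $N$ of scales by a power of $1/\alpha\beta$. The main term is then estimated in $L^1$, where $N$ affects nothing but the threshold $\tau$ of Lemma \ref{spread}.

\subsection{Lebesgue exponents}
Inequality \eqref{major} was proved using only $0\le f,g\le1$. Suppose that $f,g$ are the indicators of sets of measures $v_1,v_2$, and let $p,q>1$. If $v_1,v_2\le v$, the right side of \eqref{major} is $\lesssim_{p,q}v(v_1/v)^{1/p}(v_2/v)^{1/q}$. Otherwise the same bound holds on any subset of $\R\setminus\mathcal B$ of measure $O(v)$, because $\M(f,g)\lesssim\min(1,Mf,Mg)$. Thus $\M$ is of restricted weak type $(p,q,r)$ whenever $p,q>1$ and $1/r=1/p+1/q$, and the strong bounds follow by multilinear interpolation.

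\subsection{Sharpness}
The proof in Section \ref{s2} works with any exponent larger than $4$ in place of $5$. By \cite{AG}, the logarithm in \eqref{weak} cannot be removed, and by \cite{AB1,ABM} the space $\X$ in the two ergodic theorems cannot be replaced by $L^1$. We do not know the optimal power, and we do not expect ours to be optimal. Of the four logarithms in Lemma \ref{few}, one counts the generations of pieces, two come from \eqref{corona}, and one comes from the maximal theorem.

Lemma \ref{few} uses the positivity of the kernel. For this reason our argument gives no endpoint estimate for the bilinear Hilbert transform. Nor does it bear on the largest Orlicz class for the partial sums of a single Fourier series, where a loss of several logarithms would be too large.

\end{document}
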